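\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\mfT}{{\mathfrak T}}
\newcommand{\mfa}{{\mathfrak a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\uz}{\underline{\zeta}}
\newcommand{\uu}{\underline{u}}
\newcommand{\uw}{\underline{w}}
\newcommand{\uh}{\underline{h}}
\newcommand{\uq}{\underline{q}}
\newcommand{\uG}{\underline{G}}
\newcommand{\uD}{\underline{D}_t}
\newcommand{\sn}[1]{\langle #1\rangle}
\newcommand{\dsp}{\displaystyle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

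\title[Convergence of the Green-Naghdi hierarchy]{Convergence of the Green-Naghdi hierarchy to the free surface Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Green-Naghdi equations are the first member of a hierarchy in which, at level $N$, the horizontal velocity is a polynomial of degree $N-1$ in the vertical variable. We prove that every level can be solved by a Picard scheme, without loss of regularity. We then prove that the hierarchy converges as $N\to\infty$, faster than any power of $1/N$, to any smooth solution of the free surface Euler equations that satisfies the Rayleigh-Taylor condition. The flow may be rotational and three dimensional, the bottom may vary, and neither the amplitude nor the shallowness parameter $\mu$ has to be small. For irrotational flows in shallow water, we show that level $N$ gives the surface elevation with precision $O(\mu^{2\lceil N/2\rceil})$.
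\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}
Consider a layer of ideal incompressible fluid which moves under gravity and occupies, in dimensionless variables, the domain
$$
\Omega_t=\{(x,z)\in\R^d\times\R:\ -1+\eps b(x)<z<\eps\zeta(t,x)\},\qquad d=1,2.
$$
Here $\eps\in(0,1]$ is the ratio of the amplitude to the depth. We denote by $\mu\in(0,1]$ the squared ratio of the depth to the wavelength, and we set $h=1+\eps(\zeta-b)$. Incompressibility and the impermeability of the bottom associate with a horizontal velocity $v$ the vertical velocity
$$
w[v]=-\nabla\cdot\int_{-1+\eps b}^z v\,dz'.
$$
With $w=w[u]$ and $D_t=\partial_t+\eps u\cdot\nabla+\eps w\partial_z$, the free surface Euler equations are
\begin{equation}\label{Euler}
\left\{
\begin{array}{l}
\dsp \partial_t\zeta+\nabla\cdot\int_{-1+\eps b}^{\eps\zeta}u\,dz=0,\vspace{1mm}\\
D_tu+\nabla\zeta+\nabla p=0,\qquad \mu D_tw+\partial_zp=0\quad\mbox{ in }\Omega_t,\qquad p_{\vert z=\eps\zeta}=0,
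\end{array}\right.
\end{equation}
where $p$ is the non-hydrostatic pressure. Their Cauchy theory rests on the positivity of the Rayleigh-Taylor coefficient
$$
\mfa=1+\eps\gamma,\qquad \gamma=\mu (D_tw)_{\vert z=\eps\zeta};
$$
see \cite{AL,Lannes} for irrotational flows and \cite{CL2} for flows with vorticity.

The theory of directed fluid sheets of Green, Laws and Naghdi \cite{GLN,GN} replaces (\ref{Euler}) by a hierarchy of systems posed on $\R^d$. Shields and Webster \cite{SW} recast it as a Galerkin approximation in the vertical direction. At \emph{level} $N\ge1$, the velocity $u$ is a polynomial of degree at most $N-1$ in $z$, $w=w[u]$, and
\begin{equation}\label{GNN}
\left\{
\begin{array}{l}
\dsp \partial_t\zeta+\nabla\cdot\int_{-1+\eps b}^{\eps\zeta}u\,dz=0,\vspace{1mm}\\
\dsp \int_{\Omega_t}(D_tu+\nabla\zeta)\cdot v+\mu\, (D_tw)\,w[v]=0
\end{array}\right.
\end{equation}
for every polynomial $v$ of degree at most $N-1$ in $z$ with coefficients in $H^1(\R^d)^d$. The equivalent moment form is recalled in Appendix \ref{appmom}. Level one is the system usually called the Green-Naghdi, or Serre, equations. The higher levels and their variants are used to compute waves in intermediate depth and waves on sheared currents \cite{SW,ZDE,ZK}. Their derivation uses neither a small parameter nor irrotationality. It relies instead on the expectation, supported by computations, that (\ref{GNN}) approaches (\ref{Euler}) as the level increases.

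The existing theory concerns level one. Li \cite{Li} treated $d=1$ with a flat bottom. Alvarez-Samaniego and Lannes \cite{AL2,AL} solved the general case by a Nash-Moser scheme and proved an $O(\mu^2)$ error bound for irrotational flows. Israwi \cite{Israwi} showed that a Picard scheme suffices when $d=1$, and the loss of regularity was removed for $d=2$ in \cite{FI,DI}. Among other models of higher order, the closest result is Iguchi's justification of the Isobe-Kakinuma hierarchy \cite{Iguchi}, for potential flows, at a fixed rank and as $\mu\to0$. For rotational flows, Castro and Lannes justified a shallow water model of precision $O(\mu)$ \cite{CL2} and derived models of Green-Naghdi type \cite{CL1}. To our knowledge, neither the well-posedness of (\ref{GNN}) for $N\geq2$ nor its convergence to (\ref{Euler}) has been proved.

We answer both questions. Every level is locally well-posed (Theorem \ref{th1}). On any time interval on which a solution of (\ref{Euler}) is smooth enough and has $h$ and $\mfa$ bounded below by positive constants, the solutions of (\ref{GNN}) exist for large $N$ and converge to it, with constants independent of $\mu$ (Theorem \ref{th2} and Corollary \ref{cor}). We also obtain the precision of each fixed level for irrotational flows in shallow water (Theorem \ref{th3}).

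Our starting point is the idea of \cite{Israwi}, which goes back to \cite{Li} for flat bottoms. The derivatives of highest order occur only through the material derivative, under the operator $\mfT$ that defines the kinetic energy. This operator is therefore a symmetrizer, and the commutators are controlled by inverting it. We show that this structure persists at every level. The new difficulty is uniformity in $N$: for polynomials of degree $N$, a trace at the surface costs a factor $N$ and a vertical derivative costs $N^2$. We remove these factors from the growth rate of the energy in three ways. The leading surface term is absorbed into the symmetrizer, where it produces the weight $\mfa$. We differentiate only along vector fields which are tangent to the exact surface and preserve polynomials. The remaining linear terms that carry a factor $N$ are then of lower order, and a separate $L^2$ estimate controls them. The nonlinear terms are handled by the high order of consistency, as in the argument of Strang \cite{Strang}, which was applied to boundary integral methods for water waves in \cite{BHL}.

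\subsection{Organization of the paper}
Section \ref{wp} deals with the Cauchy problem at a fixed level. The limit $N\to\infty$ is studied in Section \ref{cv}, and the main theorem is in Section \ref{mr}. Section \ref{sw} concerns the shallow water limit. Solutions of the linearized equations are constructed in Appendix \ref{applin}, and Appendix \ref{appmom} relates (\ref{GNN}) to the usual forms of the equations.

\subsection{Notation}
Throughout, $b\in H^\infty(\R^d)$ and $s>d/2+1$. We write $|f|_r=|\Lambda^rf|_{L^2(\R^d)}$, where $\Lambda=(1-\Delta)^{1/2}$. On the strip $S=\R^d\times(0,1)$, with variables $(x,\sigma)$, we use the norms
$$
\|F\|_r=\|\Lambda^rF\|_{L^2(S)},\qquad \sn{F}_r=\sup_{0\le\sigma\le1}|F(\cdot,\sigma)|_r,
$$
where $\Lambda$ acts on $x$ only. The $L^2$ inner products are denoted by $(\cdot,\cdot)$, and
$$
IF=\int_0^\sigma F,\qquad I^*F=\int_\sigma^1F,\qquad \overline F=\int_0^1F.
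$$
The space $\cP_k$ of polynomials of degree at most $k$ in $\sigma$ carries the inner product of $L^2(0,1)$, and $\Pi_N$ is the orthogonal projector of $L^2(0,1)$ onto $\cP_{N-1}$. The \emph{degree} of a function always refers to $\sigma$. The last component of $\Phi\in\R^{d+1}$ is written $\Phi_{\rm v}$.

For $0\le\delta\le1$ we set $\Lambda^r_\delta=\Lambda^r(1-\delta^2\Delta)^{-1/2}$. These multipliers are of order $r$ uniformly in $\delta$. We use the classical product and commutator estimates (see \cite[Appendix B]{Lannes})
\begin{equation}\label{com}
\begin{array}{ll}
|fg|_r\le C|f|_s|g|_r&\quad(|r|\le s),\vspace{1mm}\\
|[\Lambda^r_\delta,f]g|_0\le C|\nabla f|_{s-1}|g|_{r-1}&\quad (0\le r\le s),
\end{array}
\end{equation}
with $C$ independent of $\delta$. On $S$, they are applied for each fixed $\sigma$.

\section{Well-posedness of the Green-Naghdi equations of level $N$}\label{wp}

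We first rewrite (\ref{GNN}) so that the space of test functions is invariant under horizontal translations. Let $\zeta_*(t,x)$ be a reference surface whose depth $h_*=1+\eps(\zeta_*-b)$ has a positive lower bound, and put
$$
z=Z(t,x,\sigma)=-1+\eps b+\sigma h_*.
$$
This change of variable preserves polynomials, and it maps $\Omega_t$ onto
$$
S_\theta=\{0<\sigma<\theta(t,x)\},\qquad\theta=h/h_*.
$$
From now on, $\partial_t$ and $\nabla$ are taken at fixed $\sigma$ unless otherwise stated. With $q=h_*u$ and $\varphi=h_*v$, the chain rule gives $w[v]=\nabla Z\cdot v-\nabla\cdot I\varphi$. Thus
$$
\begin{pmatrix}v\\ \sqrt\mu\, w[v]\end{pmatrix}=J\cE\varphi,\qquad
\cE\varphi=\begin{pmatrix}\varphi\\-\sqrt\mu\,\nabla\cdot I\varphi\end{pmatrix},\qquad
J=\begin{pmatrix}h_*^{-1}\Id&0\\ \sqrt\mu\,h_*^{-1}\nabla Z^T&1\end{pmatrix},
$$
and
$$
h_*D_t=L_q:=h_*\partial_t+\eps q\cdot\nabla+\eps\omega[q]\partial_\sigma,\qquad \omega[q]=-\nabla\cdot Iq-\sigma\partial_t\zeta_*.
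$$
Hence (\ref{GNN}) is equivalent to
\begin{equation}\label{GNs}
\left\{
\begin{array}{l}
\dsp\partial_t\zeta+\nabla\cdot\int_0^\theta q\,d\sigma=0,\vspace{1mm}\\
\dsp\int_{S_\theta}J^TL_q(J\cE q)\cdot\cE\varphi+\nabla\zeta\cdot\varphi=0\quad\mbox{ for all $\varphi$ of degree }\le N-1.
\end{array}\right.
\end{equation}
The field $(u,w)$ is divergence free and tangent to the bottom, and the first equation says that it transports the surface. The transport formula $\frac d{dt}\int_{\Omega_t}f=\int_{\Omega_t}D_tf$ therefore holds. It gives
\begin{equation}\label{reynolds}
\frac12\frac{d}{dt}\int_{S_\theta}h_*|W|^2=\int_{S_\theta}L_qW\cdot W
\end{equation}
for every polynomial $W$ with coefficients in $C_tH^1\cap C^1_tL^2$.

We take $h_*=1$ in this section, and we shall make two other choices later.

\subsection{Preliminary results}
\begin{definition}
For $r\ge0$, $\cH^r$ is the space of the fields $\Phi=\cE\varphi$, with $\varphi$ of degree at most $N-1$, such that $\|\Phi\|_r<\infty$. We set $X^r=H^r\times\cH^r$.
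\end{definition}

If $u=\sum_{j<N}u_j(x)(z+1-\eps b)^j$, then $q=\sum_{j<N}h_*^{j+1}u_j\sigma^j$. For smooth $h_*$, the condition $\cE q\in\cH^r$ thus means that $u_j$ and $\nabla\cdot u_j$ belong to $H^r$. We write $(\zeta,u)\in X^r$ if in addition $\zeta\in H^r$. For $N=d=1$ this is the energy space of \cite{Israwi}.

The space $\cH^0$ is closed in $L^2(S)^{d+1}$ and is invariant under all bounded scalar Fourier multipliers in $x$. The orthogonal projector $\bP$ onto $\cH^0$ therefore commutes with $\Lambda^r_\delta$. The next lemma is an abstract version of \cite[Lemmas 1 and 2]{Israwi}.

\begin{lemma}\label{inv}
Let $A:\cH^0\to L^2(S)^{d+1}$ be a bounded operator. Assume that, for $0\le r\le s$, $0<\delta\le 1$ and some $c_0,K>0$,
$$
(A\Phi,\Phi)\ge c_0\|\Phi\|_0^2,\qquad \|[\Lambda^r_\delta,A]\Phi\|_0\le K\|\Phi\|_{(r-1)_+}.
$$
Then $\mfT=\bP A$ is invertible on $\cH^0$, and $\|\mfT^{-1}F\|_r\le C\|F\|_r$ for $0\le r\le s$. The constant $C$ depends only on $s$, $c_0$ and $K$.
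\end{lemma}

\begin{proof}
The case $r=0$ is the Lax-Milgram lemma. Let $F\in\cH^r$, and suppose that the estimate is known for $\Phi=\mfT^{-1}F$ at the index $(r-1)_+$. Then $\Lambda^r_\delta\Phi\in\cH^0$ and
$$
\mfT\Lambda^r_\delta\Phi=\Lambda^r_\delta F-\bP[\Lambda^r_\delta,A]\Phi.
$$
Hence $c_0\|\Lambda^r_\delta\Phi\|_0\le\|F\|_r+K\|\Phi\|_{(r-1)_+}$. Let $\delta\to0$ and argue by induction on $\lceil r\rceil$.
\end{proof}

\subsection{Linear analysis}
In the rest of Section \ref{wp}, constants may depend on $N$, $\eps$, $\mu$ and $b$. Since $h_*=1$, we have $\theta=h$, and $J$ depends only on $x$. We take as unknown
$$
Y=(\zeta,Q),\qquad Q=(q,Q_{\rm v})=\cE q,
$$
regarded as a function of $(t,x)$ with values in the Euclidean space $\mathsf E=\R\times\cP_{N-1}^d\times\cP_N$. Treating the vertical velocity as an unknown subject to a linear constraint is familiar at level one; see for instance \cite{Duchene,NPT}.

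In these variables $\omega[q]=\mu^{-1/2}Q_{\rm v}$ and $w=\mu^{-1/2}(JQ)_{\rm v}$ are of order zero in $Y$, and the first equation is $\partial_t\zeta+\eps q(h)\cdot\nabla\zeta=w(h)$. The gravity term is of order zero as well. Indeed, integrating the divergence of $\int_0^{\eps\zeta}\int_{-1+\eps b}^zv\,dz'dz$ over $\R^d$ gives
$$
\int_{\Omega_t}\nabla\zeta\cdot v=\frac1\eps\int_{\R^d}\int_0^{\eps\zeta}w[v]\,dz\,dx .
$$
Extend $\bP$ by the identity on the component $\zeta$. Then (\ref{GNs}) becomes
\begin{equation}\label{sym}
\bP\Big(A_0(Y)\partial_tY+\sum_{i=1}^dA_i(Y)\partial_iY+B(Y)\Big)=0,\qquad Y=\bP Y,
\end{equation}
where, for $Y'=(\zeta',\Phi')$ and $Y''=(\zeta'',\Phi'')$ in $\mathsf E$,
\begin{align*}
A_0(Y)Y'\cdot Y''&=\zeta'\zeta''+\int_0^hJ\Phi'\cdot J\Phi''\,d\sigma,\\
A_i(Y)Y'\cdot Y''&=\eps q^i(h)\zeta'\zeta''+\eps\int_0^hq^i\,J\Phi'\cdot J\Phi''\,d\sigma,\\
B(Y)\cdot Y'&=-w(h)\zeta'+\frac1{\eps\sqrt\mu}\int_{1-\eps b}^h(J\Phi')_{\rm v}\,d\sigma\\
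&\qquad+\eps\int_0^h\Big((q\cdot\nabla J)Q+\frac{Q_{\rm v}}{\sqrt\mu}J\partial_\sigma Q\Big)\cdot J\Phi'\,d\sigma .
\end{align*}
These coefficients are polynomials in $Y$, $b$, $\nabla b$ and $\nabla^2b$. The matrices $A_0,\dots,A_d$ are symmetric, and $B(0)=0$. If $h\ge h_0>0$, then $A_0\geq c(h_0)\Id$ with $c(h_0)>0$, by the equivalence of norms on $\cP_N$. By (\ref{com}), Lemma \ref{inv} applies to the second block of $A_0$, so that $\bP A_0$ is invertible on $X^r$ for $0\le r\le s$.

Consider the linear problem
\begin{equation}\label{lin}
\bP\Big(A_0(\widetilde Y)\partial_tY+\sum_iA_i(\widetilde Y)\partial_iY-F\Big)=0,\qquad Y=\bP Y,\qquad Y_{\vert t=0}=Y_0,
\end{equation}
and the energy $E^r(Y)^2=(A_0(\widetilde Y)\Lambda^rY,\Lambda^rY)$. We set
$$
X^s_T=C([0,T];X^s)\cap C^1([0,T];X^{s-1}).
$$

\begin{proposition}\label{linprop}
Let $\widetilde Y\in X^s_T$ satisfy $|\widetilde Y|_s\le K_0$, $|\partial_t\widetilde Y|_{s-1}\le K_1$ and $\widetilde h\ge h_0>0$. For $Y_0\in X^s$ and $F\in C([0,T];H^s(\R^d;\mathsf E))$, problem (\ref{lin}) has a unique solution $Y\in X^s_T$. For $r\in\{0,s\}$,
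\begin{align}
E^r(Y(t))&\le e^{\lambda t}\Big(E^r(Y_0)+C\int_0^t|F|_r\Big),\label{linest}\\
|\partial_tY|_{s-1}&\le C(|Y|_s+|F|_{s-1}),\label{lindt}
\end{align}
where $C$ depends on $K_0,h_0$, and $\lambda$ depends on $K_0,K_1,h_0$.
\end{proposition}

\begin{proof}
Appendix \ref{applin} provides a solution in $L^\infty_tX^s\cap W^{1,\infty}_tX^{s-1}$. Any such solution satisfies (\ref{lindt}) by Lemma \ref{inv}. Let $\Theta=\Id$, or $\Theta=\Lambda^s_\delta$ with $\delta>0$. Apply $\Theta$ to (\ref{lin}) and take the inner product with $\Theta Y=\bP\Theta Y$. The projector drops out, and
\begin{equation}\label{linid}
\begin{split}
\frac d{dt}(A_0\Theta Y,\Theta Y)&=\Big(\big(\partial_tA_0+\sum_i\partial_iA_i\big)\Theta Y,\Theta Y\Big)\\
&\quad+2\Big(\Theta F-[\Theta,A_0]\partial_tY-\sum_i[\Theta,A_i]\partial_iY,\Theta Y\Big).
\end{split}
\end{equation}
The choice $\Theta=\Id$ gives (\ref{linest}) for $r=0$, and hence uniqueness. For $\Theta=\Lambda^s_\delta$, (\ref{com}) and (\ref{lindt}) bound the modulus of the right-hand side by $C(K_0,K_1,h_0)|Y|_s^2+C(K_0,h_0)|F|_s|Y|_s$. Integrating and letting $\delta\to0$ gives (\ref{linest}) for $r=s$. It also shows that $E^s(Y)^2$ is Lipschitz in time. Since $Y$ is weakly continuous in $X^s$ and $A_0$ is continuous in time with values in $L^\infty$, it follows that $Y\in C([0,T];X^s)$. The equation then gives $\partial_tY\in C([0,T];X^{s-1})$.
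\end{proof}

\subsection{Existence result}

\begin{theorem}\label{th1}
Let $N\ge1$ and $s>d/2+1$, and let $(\zeta_0,u_0)\in X^s$ satisfy $1+\eps(\zeta_0-b)\ge h_0>0$. Then (\ref{GNN}) has a unique maximal solution
$$
(\zeta,u)\in C([0,T_{max});X^s)\cap C^1([0,T_{max});X^{s-1}),\qquad T_{max}>0,
$$
with these initial data and with $\inf h(t,\cdot)>0$ for every $t$. If $T_{max}<\infty$, then
$$
|(\zeta,u)(t)|_{X^s}+\frac1{\inf h(t,\cdot)}\longrightarrow\infty\quad\mbox{ as }t\to T_{max}.
$$
The energy $|\zeta|_0^2+\int_{\Omega_t}(|u|^2+\mu w^2)$ is conserved.
\end{theorem}

\begin{remark}
No Rayleigh-Taylor condition is needed here. On the other hand, the existence time given by the proof depends on $N$ and $\mu$.
\end{remark}

\begin{proof}
Set $Y^0=Y_0$, and let $Y^{k+1}$ solve (\ref{lin}) with $\widetilde Y=Y^k$ and $F=-B(Y^k)$. The initial energy $E^s(Y_0)$ does not depend on $k$. Choose $K_0=1+2c(h_0/2)^{-1/2}E^s(Y_0)$, then $K_1$ in terms of $K_0$ and $h_0$ by means of (\ref{lindt}), and then $T$ small. Proposition \ref{linprop} gives by induction
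$$
|Y^k|_s\le K_0,\qquad|\partial_tY^k|_{s-1}\le K_1,\qquad h^k\ge h_0-CK_1T\ge h_0/2\quad\mbox{ on }[0,T].
$$
In particular $\partial_tY^k$ and $\nabla Y^k$ are bounded in $L^\infty$. The difference $Y^{k+1}-Y^k$ therefore solves (\ref{lin}) with zero data and a source bounded in $L^2$ by $C|Y^k-Y^{k-1}|_0$. By (\ref{linid}) with $\Theta=\Id$, the sequence converges in $C([0,T];X^0)$ if $T$ is small. By interpolation it converges in $C([0,T];X^{s'})$ for all $s'<s$.

The limit solves (\ref{sym}) and belongs to $L^\infty_tX^s\cap W^{1,\infty}_tX^{s-1}$. The continuity argument of Proposition \ref{linprop} uses only these bounds on the coefficients, so the limit lies in $X^s_T$. The $L^2$ estimate for differences gives uniqueness. Since $T$ depends only on an upper bound for $|Y_0|_s+1/h_0$, the continuation criterion follows. Finally, take $v=u$ in (\ref{GNN}). The first equation gives $\int_{\Omega_t}\nabla\zeta\cdot u=\frac12\frac d{dt}|\zeta|_0^2$, and (\ref{reynolds}) gives the conservation of energy.
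\end{proof}

\section{Convergence to the free surface Euler equations}\label{cv}

Let $(\uz,\uu)$ solve (\ref{Euler}) on $[0,T]$, with depth $\uh$, pressure $p$ and Rayleigh-Taylor coefficient $\mfa=1+\eps\gamma$. We now take $\zeta_*=\uz$, so that $\uu$ and $p$ are functions on $[0,T]\times S$. We assume that, on $[0,T]$,
\begin{equation}\label{hyp}
\left\{
\begin{array}{l}
\dsp|b|_{s+3}+\sum_{j=0}^2\big(|\partial_t^j\uz|_{s+3-j}+\sn{\partial_t^j\uu}_{s+3-j}\big)+\frac1{\sqrt\mu}\sn{\partial_\sigma\uu}_s\le M,\vspace{1mm}\\
\uh\ge 1/M,\qquad\mfa\ge1/M,\qquad\eps T\le M,
\end{array}\right.
\end{equation}
each of these functions being continuous in $(t,\sigma)$ with values in the indicated Sobolev space. For fixed $\eps$ and $\mu$, this only says that the solution is regular and that $\uh$ and $\mfa$ have positive lower bounds. As $\mu\to0$, a shear of size $\sqrt\mu$ corresponds to the scaling of the vorticity in \cite{CL2}.

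The accuracy of the polynomial approximation of $\uu$ is measured by
$$
\rho_N=\sup_{[0,T]}\big(\sn{\varrho}_{s+2}+\sn{\partial_t\varrho}_{s+1}+\sn{\partial_\sigma\varrho}_s\big),\qquad\varrho=\uu-\Pi_N\uu.
$$
\emph{In this section, unless otherwise stated, constants depend only on $d$, $s$ and $M$.}

\subsection{Preliminary results}
A polynomial $F$ of degree at most $2N$ satisfies the classical inverse inequalities
\begin{equation}\label{markov}
\sn{F}_r\le CN\|F\|_r,\quad\|\partial_\sigma F\|_r\le CN^2\|F\|_r,\quad\|\sigma(1-\sigma)\partial_\sigma F\|_r\le CN\|F\|_r,
\end{equation}
for all real $r$ and with an absolute constant. For scalar polynomials the first two can be found in \cite{CQ}, and the third follows from the Legendre equation $-(\sigma(1-\sigma)P_k')'=k(k+1)P_k$. Applying the scalar inequalities to $\Lambda^rF(x,\cdot)$ and integrating in $x$ gives (\ref{markov}). In particular,
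\begin{equation}\label{trace}
|\partial_\sigma^jF(\cdot,1)|_r\le CN(CN^2)^j\|F\|_r\qquad(j\ge0).
\end{equation}
The next lemma reduces integrals over $S_\theta$ to integrals over $S$.

\begin{lemma}\label{mass}
Let $\theta=1+\eta$ with $N^2|\eta|_s\le1$. Define operators $\cM_j$ on $\cP_{2N}$ by
$$
\int_0^1(\cM_jF)G\,d\sigma=\frac1{j!}\partial_\sigma^{j-1}(FG)(1),\qquad F,G\in\cP_{2N},
$$
and let $\cM$ be the finite sum $\Id+\sum_{j\ge1}\eta^j\cM_j$. For $F$, $G$ of degree at most $2N$ one has $\int_0^\theta FG\,d\sigma=\int_0^1(\cM F)G\,d\sigma$. Moreover, for $0\le r\le s$ and $0\le\tau\le1$:
\begin{itemize}
\item[(i)] $\|(\cM-\Id)F\|_r\le CN^2|\eta|_s\|F\|_r$ and $\|[\Lambda^r_\delta,\cM]F\|_0\le CN^2|\eta|_s\|F\|_{r-1}$;
\item[(ii)] $\|(\cM-\Id-\eta\cM_1)F\|_r\le CN^4|\eta|_s|\eta|_r\|F\|_s$;
\item[(iii)] $|F(\cdot,1+\tau\eta)|_s\le|F(\cdot,1)|_s+CN^3|\eta|_s\|F\|_s$.
\end{itemize}
\end{lemma}

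\begin{proof}
The identity is Taylor's formula at $\sigma=1$. By the Leibniz rule and the scalar version of (\ref{trace}), the norm of $\cM_j$ is at most $(CN^2)^j/j!$. The $\cM_j$ commute with $\Lambda^r_\delta$, and $|\eta^j|_r\le(C|\eta|_s)^{j-1}|\eta|_r$. We obtain (i) and (ii) by applying (\ref{com}) to each term and summing. For (iii), write $F(\cdot,1+\tau\eta)=\sum_j(\tau\eta)^j\partial_\sigma^jF(\cdot,1)/j!$ and use (\ref{trace}).
\end{proof}

We compare the solution of (\ref{GNs}) with $(\uz,q^a)$, where $q^a=\uh\,\Pi_N\uu$. Set $\uq=\uh\,\uu$, $U^a=J\cE q^a$, $\underline U=J\cE\uq$, and
$$
G^a=J^TL_{q^a}U^a+(\nabla\uz,0),\qquad\uG=J^TL_{\uq}\underline U+(\nabla\uz,0).
$$

\begin{lemma}\label{cons}
Assume (\ref{hyp}) and $\rho_N\le\sqrt\mu$. Then:
\begin{itemize}
\item[(i)] $\sn{J-\Id}_{s+1}+\sn{\partial_tJ}_s+\sn{\partial_\sigma J}_s\le C\eps$ and $|\gamma|_{s+1}+|\partial_t\gamma|_s\le C$;
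\item[(ii)] $\sn{q^a}_{s+2}+\sn{\nabla U^a}_s+\mu^{-1/2}\sn{\partial_\sigma U^a}_s+\sn{G^a}_s\le C$ and $\sn{G^a-\uG}_s\le C\rho_N$;
\item[(iii)] $\partial_t\uz+\nabla\cdot\overline{q^a}=0$, and $|\omega[q^a](\cdot,\sigma)|_s\le C\sigma(1-\sigma)$ for $0\le\sigma\le1$;
\item[(iv)] for $\Phi=\cE\varphi\in\cH^0$, one has $(\uG,\Phi)=0$ and $(\uG\cdot\Phi)_{\vert\sigma=1}=-\uh\gamma\,\nabla\cdot\overline\varphi$.
\end{itemize}
\end{lemma}

\begin{proof}
The bounds on $J$ follow from $\uh-1=\eps(\uz-b)$ and $\nabla Z=\eps\nabla b+\sigma\nabla\uh$. Those on $\gamma$ follow from
$$
\gamma=\mu(\partial_t+\eps\uu\cdot\nabla)\big(\eps\uu\cdot\nabla\uz-\nabla\cdot\overline{\uq}\big),
$$
where $\uu$ is evaluated at $\sigma=1$.

For (ii), let $u^a=\uu-\varrho$, so that $U^a=\big(u^a,\sqrt\mu(\nabla Z\cdot u^a-\nabla\cdot Iq^a)\big)$. We have $\sn{\partial_\sigma u^a}_s\le(M+1)\sqrt\mu$, and the first bound follows from the product estimate. The second one follows in the same way from
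$$
\uG-G^a=J^TL_{q^a}\big(J\cE(\uh\varrho)\big)+\eps J^T\big(\uh\varrho\cdot\nabla-(\nabla\cdot I(\uh\varrho))\partial_\sigma\big)\underline U.
$$

Since $\Pi_N$ preserves averages, $\overline{q^a}=\overline{\uq}$. This gives the identity in (iii), and shows that $\omega[q^a]$ vanishes at $\sigma=0$ and $\sigma=1$. The estimate follows because $\sn{\partial_\sigma\omega[q^a]}_s\le C$.

Finally, by the chain rule, the momentum equations in (\ref{Euler}) read
$$
\uG=-(\nabla p,\mu^{-1/2}\partial_\sigma p).
$$
We have $\nabla\cdot\varphi+\mu^{-1/2}\partial_\sigma\Phi_{\rm v}=0$, $\Phi_{\rm v}=0$ at $\sigma=0$, and $p=0$ at $\sigma=1$. An integration by parts gives $(\uG,\Phi)=0$. At $\sigma=1$ we have $\uG=(0,\mu^{-1/2}\uh\gamma)$ and $\Phi_{\rm v}=-\sqrt\mu\,\nabla\cdot\overline\varphi$, which proves (iv).
\end{proof}

\subsection{Stability analysis}
Let $(\zeta,q)$ be the solution of (\ref{GNs}) given by Theorem \ref{th1} for the initial data $(\uz,q^a)_{\vert t=0}$. We set
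$$
\xi=\zeta-\uz,\qquad\chi=q-q^a,\qquad R=\cE\chi,\qquad y_r=|\xi|_r+\|R\|_r.
$$
Then $\theta=1+\eta$ with $\eta=\eps\xi/\uh$. We work on an interval $[0,T']\subset[0,T]$ on which this solution exists and
\begin{equation}\label{boot}
y_s\le\kappa\sqrt\mu\,N^{-4},\qquad\rho_N\le\sqrt\mu\,N^{-1}.
\end{equation}
It follows that
\begin{equation}\label{eta}
|\eta|_r\le C\eps y_r\quad(0\le r\le s),\qquad N^4|\eta|_s\le C\kappa\eps\sqrt\mu.
\end{equation}
We fix $\kappa=\kappa(d,s,M)\le1$ so small that Lemma \ref{mass} applies, that $\theta\ge1/2$, and that
\begin{equation}\label{equiv}
\frac12\|F\|_0^2\le\int_{S_\theta}|F|^2\le2\|F\|_0^2\quad\mbox{ for $F$ of degree at most $2N$.}
\end{equation}
Let $\cL\Phi=J^TL_q(J\Phi)$. For $\Phi\in\cH^0$, $J\Phi$ has degree at most $N$. The operator $L_q$ raises the degree by at most $N-1$, and $J^T$ raises it by at most one. Thus $\cL\Phi$ and $G^a$ have degree at most $2N$, and $\cM$ can be applied to them.

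\begin{lemma}\label{erreq}
Under (\ref{hyp}) and (\ref{boot}), the error satisfies
\begin{equation}\label{err}
\left\{
\begin{array}{l}
\partial_t\xi+\eps\beta\cdot\nabla\xi+\nabla\cdot\overline\chi=f,\vspace{1mm}\\
\bP\big(\cM\cL R+(\nabla(\mfa\xi),0)\big)=F,
\end{array}\right.
\end{equation}
where $|\beta|_s\le C$ and, for $0\le r\le s$, $|f|_r\le C\eps y_r$ and $\|F\|_r\le C(\eps y_r+\rho_N)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} By Lemma \ref{cons} (iii), $\partial_t\xi+\nabla\cdot\overline\chi+\nabla\cdot\int_1^\theta q\,d\sigma=0$. This is the first equation, with
$$
\beta=\frac{q(\cdot,\theta)}{\uh},\qquad f=-\eps\xi\,q(\cdot,\theta)\cdot\nabla\frac1{\uh}-\eta\int_0^1(\nabla\cdot q)(\cdot,1+\tau\eta)\,d\tau.
$$
Since $\nabla\cdot\chi=-\mu^{-1/2}\partial_\sigma R_{\rm v}$, (\ref{markov}) and (\ref{boot}) give
\begin{equation}\label{qbound}
\sn{q}_s+\sn{\nabla\cdot q}_s\le C+C\mu^{-1/2}N^3y_s\le C.
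\end{equation}
The bounds on $\beta$ and $f$ follow from Lemma \ref{mass} (iii) and (\ref{eta}).

\textbf{Step 2.} We have $L_q-L_{q^a}=\eps(\chi\cdot\nabla+\mu^{-1/2}R_{\rm v}\partial_\sigma)$. For $\Phi=\cE\varphi\in\cH^0$, the second equation of (\ref{GNs}) reads
\begin{equation}\label{split}
(\cM\cL R,\Phi)+(\nabla\xi,\overline\varphi)+\ell_1+\ell_2+(\cM G^a,\Phi)=0,
\end{equation}
with
$$
\ell_1=\big(\cM J^T(L_q-L_{q^a})U^a,\Phi\big),\qquad\ell_2=\int_{\R^d}\nabla\xi\cdot\int_1^\theta\varphi\,d\sigma\,dx.
$$

\noindent$\bullet$ Estimate of $\ell_1$. Lemma \ref{cons} (i)--(ii) and Lemma \ref{mass} (i) give $|\ell_1|\le C\eps y_r\|\Phi\|_{-r}$.

\noindent$\bullet$ Estimate of $\ell_2$. Here the derivative must be removed from $\xi$. We use
$$
\int_1^\theta\varphi\,d\sigma=\sum_{j\ge1}\frac{\eta^j}{j!}\partial_\sigma^{j-1}\varphi(\cdot,1),\qquad
\eta^j\nabla\xi=\frac{\eps^j}{(j+1)\uh^j}\nabla(\xi^{j+1}).
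$$
Integrating by parts and using $\nabla\cdot\varphi=-\mu^{-1/2}\partial_\sigma\Phi_{\rm v}$, we obtain
$$
\ell_2=\sum_{j\ge1}\frac1{(j+1)!}\int_{\R^d}\xi\eta^j\Big(\frac1{\sqrt\mu}\partial_\sigma^j\Phi_{\rm v}+j\frac{\nabla\uh}{\uh}\cdot\partial_\sigma^{j-1}\varphi\Big)_{\vert\sigma=1}dx.
$$
By (\ref{trace}) and (\ref{eta}),
$$
|\ell_2|\le C\mu^{-1/2}N^3|\eta|_s|\xi|_r\|\Phi\|_{-r}\le C\eps y_r\|\Phi\|_{-r}.
$$

\noindent$\bullet$ Estimate of $(\cM G^a,\Phi)$. Note that $(\eta\cM_1G^a,\Phi)=\int_{\R^d}\eta\,(G^a\cdot\Phi)_{\vert\sigma=1}$. A direct estimate of this term would lose a factor $N$. However, Lemma \ref{cons} (iv) and the relation $\eta\uh=\eps\xi$ show that
$$
(\cM G^a,\Phi)=\eps(\nabla(\gamma\xi),\overline\varphi)+\ell_3,
$$
where
$$
\ell_3=(G^a-\uG,\Phi)+\int_{\R^d}\eta\,\big((G^a-\uG)\cdot\Phi\big)_{\vert\sigma=1}+\big((\cM-\Id-\eta\cM_1)G^a,\Phi\big).
$$
By Lemma \ref{cons} (ii), (\ref{trace}) and Lemma \ref{mass} (ii),
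$$
|\ell_3|\le C\big(\rho_N+N\rho_N|\eta|_r+N^4|\eta|_s|\eta|_r\big)\|\Phi\|_{-r}\le C(\rho_N+\eps y_r)\|\Phi\|_{-r}.
$$

Since $\mfa=1+\eps\gamma$, (\ref{split}) is the second equation of (\ref{err}), where $F\in\cH^0$ represents the linear form $-(\ell_1+\ell_2+\ell_3)$. Taking for $\Phi$ frequency truncations of $\Lambda^{2r}F$ gives the bound on $\|F\|_r$.
\end{proof}

\begin{proposition}\label{stab}
Under (\ref{hyp}) and (\ref{boot}), one has, for $0\le t\le T'$ and $0\le r\le s$,
$$
y_r(t)\le CN^rt\rho_N,\qquad|\partial_t\xi|_{s-1}+\|\partial_tR\|_{s-1}\le CN^s(1+t)\rho_N.
$$
\end{proposition}

\begin{proof}
Set $m=y_s+Ny_{s-1}$. Since $N\lambda^{s-1}\le\lambda^s+N^s$ for $\lambda\geq1$, we have
\begin{equation}\label{interp}
m\le C(y_s+N^sy_0).
\end{equation}

\textbf{Step 1.} We estimate the transport terms. Write $\cL=B_0\partial_t+\eps\cL'$, with
$$
B_0=\uh J^TJ,\qquad\cL'=J^TJ\big(q\cdot\nabla+\omega[q]\partial_\sigma\big)+\eps^{-1}J^T(L_qJ),
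$$
where $(L_qJ)$ is the matrix obtained by applying $L_q$ to the entries of $J$. We have $\omega[q]=\omega[q^a]+\mu^{-1/2}R_{\rm v}$, so that Lemma \ref{cons} (iii), (\ref{markov}) and (\ref{boot}) give
$$
|\omega[q](\cdot,\sigma)|_s\le C\big(\sigma(1-\sigma)+N^{-2}\big).
$$
By (\ref{markov}), $\|(\sigma(1-\sigma)+N^{-2})\partial_\sigma R\|_{s-1}\le CN\|R\|_{s-1}$. Lemma \ref{cons} (i) and (\ref{qbound}) give $\sn{B_0-\Id}_s+\sn{(L_qJ)}_s\le C\eps$. Hence (\ref{com}) yields
\begin{equation}\label{transp}
\|\cL'R\|_{s-1}+\|[\Lambda^s_\delta,\cL']R\|_0\le Cm.
\end{equation}

\textbf{Step 2.} We estimate $\partial_tR$. By (\ref{equiv}), for $\Phi\in\cH^0$,
$$
(\cM B_0\Phi,\Phi)=\int_{S_\theta}\uh|J\Phi|^2\ge C^{-1}\|\Phi\|_0^2.
$$
By Lemma \ref{mass} (i) and (\ref{com}), $A=\cM B_0$ satisfies the commutator hypothesis of Lemma \ref{inv} with $K\le C$. The second equation of (\ref{err}) reads
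$$
\bP A\,\partial_tR=F-\bP\big(\eps\cM\cL'R+(\nabla(\mfa\xi),0)\big).
$$
Lemma \ref{inv}, (\ref{transp}) and the first equation of (\ref{err}) therefore give
\begin{equation}\label{dtR}
|\partial_t\xi|_{s-1}+\|\partial_tR\|_{s-1}+\|\cL R\|_{s-1}\le C(m+\rho_N).
\end{equation}
Now
$$
[\Lambda^s_\delta,\cM\cL]R=[\Lambda^s_\delta,\cM]\cL R+\cM\big([\Lambda^s_\delta,B_0]\partial_tR+\eps[\Lambda^s_\delta,\cL']R\big),
$$
and $N^2|\eta|_s\le C\eps$. Consequently
\begin{equation}\label{maincom}
\|[\Lambda^s_\delta,\cM\cL]R\|_0\le C\eps(m+\rho_N).
\end{equation}

\textbf{Step 3.} For $\Theta=\Id$, or $\Theta=\Lambda^s_\delta$ with $\delta>0$, define
$$
E_\Theta=\int_{\R^d}\mfa(\Theta\xi)^2+\int_{S_\theta}\uh|J\Theta R|^2.
$$
By (\ref{hyp}) and (\ref{equiv}), $E_\Theta$ is uniformly equivalent to $|\Theta\xi|_0^2+\|\Theta R\|_0^2$. By (\ref{reynolds}), the time derivative of its second term is $2(\cM\cL\Theta R,\Theta R)$. Apply $\Theta$ to (\ref{err}), and take the inner products with $\mfa\Theta\xi$ and $\Theta R$. The terms $(\nabla\cdot\Theta\overline\chi,\mfa\Theta\xi)$ and $(\nabla(\mfa\Theta\xi),\Theta\overline\chi)$ cancel, and we are left with
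\begin{align*}
\frac12\frac{d}{dt}E_\Theta&=\frac\eps2\big((\partial_t\gamma+\nabla\cdot(\mfa\beta))\Theta\xi,\Theta\xi\big)+(\Theta f,\mfa\Theta\xi)+(\Theta F,\Theta R)\\
&\quad-\eps([\Theta,\beta]\cdot\nabla\xi,\mfa\Theta\xi)-\eps(\nabla[\Theta,\gamma]\xi,\Theta\overline\chi)-([\Theta,\cM\cL]R,\Theta R).
\end{align*}

For $\Theta=\Id$ the second line vanishes, and the first is bounded by $C(\eps y_0+\rho_N)y_0$. Since $y_0(0)=0$ and $\eps T\le M$, Gronwall's lemma gives $y_0(t)\le Ct\rho_N$.

For $\Theta=\Lambda^s_\delta$ we use (\ref{com}), (\ref{maincom}) and $\nabla[\Theta,\gamma]\xi=[\Theta,\nabla\gamma]\xi+[\Theta,\gamma]\nabla\xi$. The right-hand side is then at most $C(\eps m+\rho_N)y_s$. By (\ref{interp}) and the bound on $y_0$, we have $\eps m\le C(\eps y_s+N^s\rho_N)$. Integrating and letting $\delta\to0$, we find
$$
y_s(t)^2\le C\int_0^t(\eps y_s+N^s\rho_N)\,y_s\,dt'.
$$
Hence $y_s(t)\le CN^st\rho_N$. The bound on $y_r$ follows by interpolation, and that on the time derivatives follows from (\ref{dtR}) and (\ref{interp}).
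\end{proof}

\subsection{Main result}\label{mr}
The velocity of level $N$ is a polynomial in $z$, so it is defined on the exact fluid domain. In the following statement the two velocities are compared at the same physical point of that domain.

\begin{theorem}\label{th2}
Let $s>d/2+1$ and $M\geq1$. There exist $c,C>0$, depending only on $d$, $s$ and $M$, with the following property. Let $\eps,\mu\in(0,1]$, let $(\uz,\uu)$ be a solution of (\ref{Euler}) satisfying (\ref{hyp}) on $[0,T]$, and let $N\ge1$ be such that
\begin{equation}\label{small}
(1+T)\rho_N\le c\sqrt\mu\,N^{-s-4}.
\end{equation}
Then the solution $(\zeta,u)$ of (\ref{GNN}) with initial data $(\uz,\Pi_N\uu)_{\vert t=0}$ exists in $X^s$ on the whole interval $[0,T]$. For $0\le t\le T$ and $0\le r\le s$,
\begin{equation}\label{mainest}
|\zeta-\uz|_r+\|u-\uu\|_r+\sqrt\mu\,\|w-\uw\|_r\le C(1+t)N^r\rho_N.
\end{equation}
\end{theorem}

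\begin{corollary}\label{cor}
Assume (\ref{hyp}) and that, for some integer $k>s+7$,
$$
\sum_{j=1}^k\big(\|\partial_\sigma^j\uu\|_{s+2}+\|\partial_\sigma^j\partial_t\uu\|_{s+1}\big)\le M\sqrt\mu\quad\mbox{ on }[0,T].
$$
There is $C_k=C(k,d,s,M)$ such that, whenever $N^{k-s-7}\ge C_k(1+T)$, the solution of level $N$ exists on $[0,T]$ and the left-hand side of (\ref{mainest}) is at most
$$
C_k\sqrt\mu\,(1+t)\,N^{r+3-k}.
$$
In particular, fix $\eps$ and $\mu$, and let $(\uz,\uu)\in C^2([0,T];H^\infty(\R^d)\times H^\infty(S))$ be any solution of (\ref{Euler}) with $\inf\uh>0$ and $\inf\mfa>0$. Then, for every $s$, the solutions of level $N$ exist in $X^s$ on $[0,T]$ for all large $N$, and they converge to $(\uz,\uu)$ in the norms of (\ref{mainest}) faster than any power of $1/N$.
\end{corollary}

\begin{remark}
The choice $\eps=\mu=1$ is allowed, and no smallness is required of the wave, the bottom, the vorticity or $T$. When $\eps$ is small, the estimates hold for times of order $1/\eps$. We do not claim that the threshold $k>s+7$ is optimal.
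\end{remark}

\begin{remark}
If $\uu$ and $\partial_t\uu$ extend to bounded holomorphic functions of $\sigma$ near $[0,1]$, with values in $H^{s+2}$ and uniformly in time, then their Legendre coefficients decay geometrically. In this case $\rho_N$, and therefore the error, is exponentially small in $N$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th2}]
The initial data belong to $X^s$, and $y_s(0)=0$. If $c\le1$, the second condition in (\ref{boot}) holds. As long as the first one holds, Proposition \ref{stab} and (\ref{small}) give $y_s\le Cc\sqrt\mu N^{-4}$. Choose $c$ so that $Cc\le\kappa/2$. Since $y_s$ is continuous, (\ref{boot}) holds on $[0,T]\cap[0,T_{max})$. On this interval the $X^s$ norm of the solution is bounded and $h=\theta\uh\ge1/(2M)$. Theorem \ref{th1} gives $T_{max}>T$. Finally,
$$
\big(u-\uu,\sqrt\mu\,(w-\uw)\big)=J\big(R-\cE(\uh\varrho)\big),
$$
so that (\ref{mainest}) follows from Proposition \ref{stab}.
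\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Legendre projection satisfies $|g-\Pi_Ng|_{L^2(0,1)}\le C_kN^{-k}|g|_{H^k(0,1)}$; see \cite{CQ}. Applying this to $\Lambda^r(F-\overline F)(x,\cdot)$, we get
$$
\|F-\Pi_NF\|_r\le C_kN^{-k}\sum_{j=1}^k\|\partial_\sigma^jF\|_r.
$$
Write $F-\Pi_NF=\sum_{l\ge0}(\Pi_{2^{l+1}N}-\Pi_{2^lN})F$ and apply (\ref{markov}) to each term. Since $k>3$, the series converges, and
$$
\sn{F-\Pi_NF}_r+\sn{\partial_\sigma(F-\Pi_NF)}_r\le C_kN^{3-k}\sum_{j=1}^k\|\partial_\sigma^jF\|_r.
$$
Thus $\rho_N\le C_kM\sqrt\mu N^{3-k}$, and Theorem \ref{th2} applies. For fixed $\eps$ and $\mu$, a smooth solution satisfies the hypotheses for all $s$ and $k$, with $M$ depending on $s$ and $k$.
\end{proof}

\section{Precision of level $N$ in shallow water}\label{sw}

We now fix $N$ and $T$, and we set $n=\lceil N/2\rceil$. We consider a family of solutions of (\ref{Euler}) on $[0,T]$, indexed by $(\eps,\mu)$, with the following properties:
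\begin{itemize}
\item[(H1)] $\uh$ has a uniform positive lower bound and, for $j\le2$ and every $k$, $\partial_t^j(\uz,\uu)$ is uniformly bounded in $C([0,T];H^k(\R^d)\times H^k(S))$;
\item[(H2)] the flows are irrotational; in particular $\partial_z\uu=\mu\nabla\uw$ in the variables $(x,z)$.
\end{itemize}
We write $F=O(\mu^a)$ if, for every $r$, there are $C_r,\mu_r>0$ such that $\sn{F}_r\le C_r\mu^a$ on $[0,T]$ for $\mu\le\mu_r$. For such a family, Theorem \ref{th2} will give an error $O(\mu^n)$. We show that the exponent doubles for the surface elevation and the averaged velocity. The reason is that the truncation acts on the high vertical moments, and it reaches the low ones only through a chain of couplings of size $\mu$.

\subsection{Preliminary results}
\begin{definition}
Let $m\ge0$ and $0\le i\le n$ be integers. We write $F\in\cB^m$ if
$$
\partial_\sigma^kF=O\big(\mu^{\lceil(k-m)_+/2\rceil}\big)\quad\mbox{ for all }k\ge0.
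$$
We write $f\in\cK^m_i$ if $f=O(\mu^n)$ and
$$
\int_0^1\sigma^kf\,d\sigma=O\big(\mu^{\min\{n+i,\;2n-\lceil(k+m)/2\rceil\}}\big)\quad\mbox{ for all }k\ge0.
$$
\end{definition}

These classes increase with $m$ and are stable under $\nabla$ and under averaging. One has $\sigma\in\cB^1$, $\cB^m\cB^{m'}\subset\cB^{m+m'}$ and $\partial_\sigma\cB^{m+1}\subset\cB^m$, and the operators $I$, $I^*$ map $\cB^m$ into $\cB^{m+1}$. The class $\cK_i^0$ contains every $O(\mu^{2n})$ function, and every $O(\mu^{n+i})$ function that does not depend on $\sigma$.

\begin{lemma}\label{rules}
Let $f\in\cK^m_i$.
\begin{itemize}
\item[(i)] If $F\in\cB^{m'}$, then $Ff\in\cK_i^{m+m'}$.
\item[(ii)] $If$ and $I^*f$ belong to $\cK^{m+1}_i$.
\item[(iii)] If $F\in\cB^{m'+1}$ vanishes at $\sigma=0$ and $\sigma=1$, and if $\partial_\sigma f=O(\mu^n)$, then $F\partial_\sigma f\in\cK_i^{m+m'}$.
\item[(iv)] If $i<n$, then $\mu\cK^2_i\subset\cK^0_{i+1}$.
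\end{itemize}
\end{lemma}

\begin{proof}
By Taylor's formula, $F=\sum_{l<m'+2n}F_l\sigma^l+O(\mu^n)$, where $F_l=O(\mu^{\lceil(l-m')_+/2\rceil})$ does not depend on $\sigma$. The remainder contributes $O(\mu^{2n})$ to $Ff$. For the other terms, (i) follows from
$$
\Big\lceil\frac{k+l+m}2\Big\rceil\le\Big\lceil\frac{k+m+m'}2\Big\rceil+\Big\lceil\frac{(l-m')_+}2\Big\rceil.
$$
Point (ii) holds because $I$ and $I^*$ are adjoint to each other and map $\cP_k$ into $\cP_{k+1}$. For (iii), write $\int_0^1\sigma^kF\partial_\sigma f=-\int_0^1f\partial_\sigma(\sigma^kF)$, note that $\partial_\sigma(\sigma^kF)\in\cB^{k+m'}$, and use the moment of order zero in (i). Point (iv) is immediate from the definition.
\end{proof}

\subsection{Error estimate}

\begin{theorem}\label{th3}
Let $N\ge1$, and assume (H1) and (H2). For every $s>d/2+1$ there exist $\mu_0,C>0$, independent of $\eps$, such that for $\mu\le\mu_0$ the solution of (\ref{GNN}) with initial data $(\uz,\Pi_N\uu)_{\vert t=0}$ exists on $[0,T]$ and satisfies
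$$
\sup_{[0,T]}\big(|\zeta-\uz|_s+|\overline u-\overline{\uu}|_s\big)\le C\mu^{2\lceil N/2\rceil}.
$$
Here each velocity is averaged over its own water column.
\end{theorem}

\begin{remark}
For given $N$ and $s$, the proof uses only finitely many of the bounds in (H1). Such bounds come from the theory of irrotational water waves \cite{AL,Lannes}. For $N=1$ we recover the precision $O(\mu^2)$ of \cite{AL}. A similar doubling of the exponent was found by Iguchi \cite{Iguchi} for the Isobe-Kakinuma model, by a different method.
\end{remark}

\begin{remark}
The exponent is that of the linear dispersion relation. Over a flat bottom, at wave number $\nu$, the phase velocity $c_N$ of level $N$ is given by
$$
c_N^{-2}=\min\Big\{\int_0^1(g')^2+\mu\nu^2g^2:\ g\in\cP_N,\ g(0)=0,\ g(1)=1\Big\}.
$$
The exact value is the minimum without the restriction $g\in\cP_N$, attained at $g_*=\sinh(\sqrt\mu\nu\sigma)/\sinh(\sqrt\mu\nu)$. The difference between the two minima is the squared distance, for this quadratic form, from $g_*$ to the admissible polynomials. It is of exact order $(\mu\nu^2)^{2n}$ as $\mu\nu^2\to0$.
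\end{remark}

\begin{proof}
\textbf{Step 1.} We write each solution in its own coordinates, that is, with $h_*=h$ and $\theta=1$. Then
$$
w=\nabla Z\cdot u-\nabla\cdot(hIu),\qquad \nabla Z=\eps\nabla b+\sigma\nabla h,
$$
$$
D_t=\partial_t+\eps u\cdot\nabla+\eps\varpi\partial_\sigma,\qquad\varpi=-\frac1h\nabla\cdot\big(hI(u-\overline u)\big),
$$
and $\varpi$ vanishes at $\sigma=0,1$. Both solutions satisfy $\partial_t\zeta+\nabla\cdot(h\overline u)=0$. Define
\begin{equation}\label{Nop}
\mathcal N(\zeta,u)=D_tu+\nabla\zeta+\mu\big((D_tw)\nabla Z+\nabla(hI^*D_tw)\big).
\end{equation}
After an integration by parts, the second equation of (\ref{GNN}) reads $\Pi_N\mathcal N(\zeta,u)=0$. For the Euler solution $p=\mu\uh I^*\uD\uw$, so that $\mathcal N(\uz,\uu)=0$.

\textbf{Step 2.} In the variables $(x,z)$, (H2) and incompressibility give
$$
\partial_z^{2l}\uu=(-\mu\nabla\nabla\cdot)^l\uu,\qquad\partial_z^{2l+1}\uu=\mu(-\mu\nabla\nabla\cdot)^l\nabla\uw.
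$$
Since $\partial_\sigma^k=\uh^k\partial_z^k$, (H1) shows that $\uu,\partial_t\uu\in\cB^0$. With $V=\overline{\uu}$, we deduce
\begin{equation}\label{back}
\uw,\ \uD\uw,\ \underline\varpi\in\cB^1,\qquad\partial_\sigma\uu\in\mu\cB^1,\qquad\uu-V\in\mu\cB^2,\qquad\underline\varpi\in\mu\cB^3.
\end{equation}
Moreover $\mfa=1+O(\mu)$, and $\rho_N\le C\mu^n$ because $\Pi_N$ preserves Taylor polynomials of degree $N-1$. For each $s$, (\ref{hyp}) and (\ref{small}) therefore hold when $\mu$ is small. The solution of level $N$ then exists on $[0,T]$, and Proposition \ref{stab} shows that $\xi$, $\chi$ and their time derivatives are $O(\mu^n)$.

Let $e=u-\uu$ be the difference of the velocities at equal $\sigma$, in the coordinates of Step 1. In the notation of Section \ref{cv},
$$
e(\sigma)=\uh^{-1}\big(\chi(\theta\sigma)+q^a(\theta\sigma)-q^a(\sigma)\big)-\varrho(\sigma).
$$
Hence $e$, $\partial_te$ and $\partial_\sigma e$ are $O(\mu^n)$, and $\Pi_Ne=0$ at $t=0$.

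\textbf{Step 3.} We prove by induction on $i\le n$ that
\begin{equation}\label{ind}
\xi,\ \partial_t\xi=O(\mu^{n+i}),\qquad e,\ \partial_te\in\cK^0_i.
\end{equation}
The case $i=0$ is Step 2. Assume (\ref{ind}) for some $i<n$. All terms that are at least quadratic in the errors are $O(\mu^{2n})$. By Lemma \ref{rules} (i)--(ii), the functions $w-\uw$, $\partial_t(w-\uw)$ and $\varpi-\underline\varpi$ belong to $\cK^1_i$. Using also (\ref{back}) and Lemma \ref{rules} (iii), we get
$$
D_tw-\uD\uw=\uD(w-\uw)+\eps e\cdot\nabla\uw+\eps(\varpi-\underline\varpi)\partial_\sigma\uw+O(\mu^{2n})\in\cK^1_i.
$$
The factors of $\mu$ in (\ref{Nop}) for the two solutions therefore differ by an element of $\cK^2_i$. Next,
\begin{align*}
D_tu-\uD\uu&=\partial_te+\eps V\cdot\nabla e+\eps e\cdot\nabla V+O(\mu^{2n})\\
&\quad+\eps\Big((\uu-V)\cdot\nabla e+e\cdot\nabla(\uu-V)+\underline\varpi\partial_\sigma e+(\varpi-\underline\varpi)\partial_\sigma\uu\Big),
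\end{align*}
and the second line belongs to $\mu\cK^2_i$ by (\ref{back}) and Lemma \ref{rules}. Set $e_k=\int_0^1\sigma^ke\,d\sigma$. By Lemma \ref{rules} (iv), there is $g\in\cK^0_{i+1}$ such that
$$
\left\{
\begin{array}{l}
\partial_t\xi+\nabla\cdot(\uh e_0+\eps\xi V)=O(\mu^{2n}),\vspace{1mm}\\
\dsp\partial_te_k+\eps V\cdot\nabla e_k+\eps e_k\cdot\nabla V+\frac{\nabla\xi}{k+1}=\int_0^1\sigma^kg\,d\sigma,\qquad0\le k<N,
\end{array}\right.
$$
with zero initial data.

The equations for $(\xi,e_0)$ form the linearized shallow water system, which is symmetrized by $\mathrm{diag}(1,\uh\,\Id)$. Its source is $O(\mu^{n+i+1})$, so the same is true of $\xi$, $e_0$ and their time derivatives. For $1\le k<N$ we then have a transport equation for $e_k$. It gives, for $e_k$ and $\partial_te_k$, the bound required by $\cK^0_{i+1}$. For $k\ge N$ we have $2n-\lceil k/2\rceil\le n$, and the required bound is already known. This proves (\ref{ind}) at rank $i+1$. For $i=n$ we obtain $\xi=O(\mu^{2n})$ and $e_0=O(\mu^{2n})$.
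\end{proof}

\appendix

\section{Construction of solutions of the linear problem}\label{applin}

Under the hypotheses of Proposition \ref{linprop}, let $\delta>0$ and consider
$$
\bP\Big(A_0\partial_tY_\delta+\sum_i\Lambda^0_\delta A_i\partial_i\Lambda^0_\delta Y_\delta-F\Big)=0,\qquad Y_\delta=\bP Y_\delta,\qquad Y_\delta(0)=Y_0.
$$
The operators $\partial_i\Lambda^0_\delta$ are bounded on $H^s$. By Lemma \ref{inv}, $(\bP A_0)^{-1}$ is bounded on $X^s$, and it depends continuously on $t$ because $\bP A_0$ does. This is therefore a linear differential equation in $X^s$, and it has a solution $Y_\delta\in C^1([0,T];X^s)$.

Estimate (\ref{lindt}) holds for $Y_\delta$ uniformly in $\delta$. Since $\Lambda^0_\delta$ is self-adjoint, (\ref{linid}) holds with $\Theta=\Lambda^s$, provided that $Y_\delta$ is replaced by $\Lambda^0_\delta Y_\delta$ in the terms containing $A_1,\dots,A_d$. By (\ref{com}) and Gronwall's lemma, $Y_\delta$ is bounded in $L^\infty_tX^s\cap W^{1,\infty}_tX^{s-1}$. A subsequence converges weakly-$*$ as $\delta\to0$. The equation is linear and $\Lambda^0_\delta\to\Id$ strongly, so the limit solves (\ref{lin}).

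\section{The moment form of the equations}\label{appmom}

Let $(\zeta,u)$ solve (\ref{GNN}), and return to the variables $(x,z)$. Let $p$ be the polynomial of degree at most $N+1$ in $z$ which vanishes at the surface and for which $-\partial_zp$ is, on each water column, the orthogonal projection of $\mu D_tw$ onto the polynomials of degree at most $N$. For every test field $v$,
$$
\int_{\Omega_t}\mu(D_tw)\,w[v]=-\int_{\Omega_t}\partial_zp\;w[v]=-\int_{\Omega_t}p\,\nabla\cdot v+\eps\int_{\R^d}(p\,\nabla b\cdot v)_{\vert z=-1+\eps b}.
$$
The right-hand side is the weak form of $\int_{\Omega_t}\nabla p\cdot v$. Therefore
\begin{align*}
\int_{-1+\eps b}^{\eps\zeta}(D_tu+\nabla\zeta+\nabla p)\,z^k\,dz&=0\qquad(0\le k\le N-1),\\
\int_{-1+\eps b}^{\eps\zeta}(\mu D_tw+\partial_zp)\,z^k\,dz&=0\qquad(0\le k\le N).
\end{align*}
Conversely, if these relations hold for some $p$ vanishing at the surface, the same computation gives the second equation of (\ref{GNN}). They are the weighted momentum balances of the direct theory \cite{SW,ZDE}.

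For $N=1$, $u$ does not depend on $\sigma$, and $D_tw=a_0+\sigma a_1$ with $a_0=\eps D_t(u\cdot\nabla b)$ and $a_1=-D_t(h\nabla\cdot u)$. Averaging (\ref{Nop}) gives
$$
D_tu+\nabla\zeta+\frac\mu h\nabla\Big(h^2\Big(\frac{a_0}2+\frac{a_1}3\Big)\Big)+\mu\eps\Big(a_0+\frac{a_1}2\Big)\nabla b=0,
$$
which is the classical Green-Naghdi momentum equation.

\end{document}
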